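\documentclass{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\Hy{\mathbb H}
\newcommand\kk{\mathbf k}
\newcommand\M{\mathcal M}
\newcommand\LL{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Volume, the Chern-Simons invariant and Mahler measure]
{Hyperbolic volume, the Chern-Simons invariant and Mahler measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

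\begin{abstract}
We determine which real numbers are rational multiples of Mahler measures of
rational functions in $n$ variables over $\Q$. They are the real parts of
normalized integrals of $d\log f_1\wedge\dots\wedge d\log f_n$ over compact
semialgebraic chains. With the dilogarithm formula for the Cheeger-Simons class,
this shows that the volume and Chern-Simons invariant of every hyperbolic
3-manifold are given by Mahler measures. It also proves Chinburg's conjecture in
its form for rational functions, at every negative integer, and the analogous
statement for $L'(E,0)$ for every elliptic curve $E$ over $\Q$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T$ be the unit circle and $\mu$ the Haar probability measure on $\T^n$.

\begin{definition}
The \emph{Mahler measure} of a non-zero $P\in\C(x_1,\dots,x_n)$ is
$m(P)=\int_{\T^n}\log|P|\,d\mu$. We put
\[
\M_n=\{\,r\,m(P): r\in\Q,\ P\in\Q(x_1,\dots,x_n)^*\,\}.
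\]
This is the $\Q$-vector space spanned by the Mahler measures of integer
polynomials in $n$ variables.
\end{definition}

Smyth \cite{smyth} found that $m(1+x+y)=L'(\chi_{-3},-1)$, which is $1/2\pi$
times the volume of the figure-eight knot complement. Chinburg then conjectured
that $L'(\chi,-1)\in\M_2$ for every odd quadratic character $\chi$. A strong form
of the conjecture asks for a single integer polynomial. Both forms have been
verified for finitely many conductors \cite{ray,brv,bm,hmr}, and the first is
known in general if one allows cyclotomic coefficients \cite{hmr}. Boyd's work
raises the same question for volumes of hyperbolic 3-manifolds \cite{boyd2,brv}
and for the numbers $L'(E,0)$ attached to elliptic curves \cite{boyd1}. There too,
to our knowledge, only special cases were known.

Deninger \cite{deninger} explained such formulae by writing Mahler measures as
periods of regulators. In this paper we prove a converse. Throughout,
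\emph{semialgebraic} means semialgebraic over the field $\kk$ of real algebraic
numbers, with $\C=\R^2$.

\begin{definition}
Let $\LL_n\subset\C$ be the $\Q$-vector space spanned by the integrals
\[
I(f)=\int_{[0,1]^n}\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_n}{f_n},
\]
where $f\colon[0,1]^n\to(\C^*)^n$ is continuous and semialgebraic. We call its
elements \emph{logarithmic periods of weight $n$}.
\end{definition}

The integrand is defined on a dense open set, and we shall see that the integral
converges absolutely. Our main result is the following.

\begin{theorem}\label{main}
For every $n\ge1$,
\[
\M_n=\Bigl\{\Re\frac{\omega}{(2\pi i)^{n-1}}:\omega\in\LL_n\Bigr\}.
\]
\end{theorem}

Neumann's extended Bloch group \cite{neumann} expresses the Cheeger-Simons
invariant $i(\vol+i\cs)$ of a hyperbolic 3-manifold, modulo $\pi^2$, as a sum of
Rogers dilogarithms. These are logarithmic periods, which gives the first part of
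the next theorem.

\begin{theorem}\label{volumes}
\begin{enumerate}
\item If $M$ is an oriented hyperbolic 3-manifold of finite volume, then
\[
\frac{\vol(M)}{\pi}\in\M_2\qquad\text{and}\qquad\frac{\cs(M)}{\pi^2}\log2\in\M_3 .
\]
\item If $M$ is a closed hyperbolic manifold of dimension $2n-1\ge3$, then
$\vol(M)/\pi^{n-1}\in\M_n$.
\end{enumerate}
\end{theorem}

The questions about $L$-values are answered as well.

\begin{theorem}\label{lvalues}
\begin{enumerate}
\item Let $n\ge2$ and let $\chi$ be a real primitive Dirichlet character with
$L(\chi,1-n)=0$. Then $L'(\chi,1-n)\in\M_n$.
\item If $F$ is a number field with exactly one complex place, then
$\zeta_F'(-1)\in\M_2$.
\item If $E$ is an elliptic curve over $\Q$, then $L'(E,0)\in\M_2$.
\end{enumerate}
\end{theorem}

We begin with Chinburg's original case, where an ideal triangulation gives an
explicit polynomial with rational coefficients (Theorem \ref{bianchi}). That
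argument works because no Galois conjugates intervene. In general a Mahler
measure sums over all branches of an algebraic function, and the main task is to
isolate a piece of one branch without adding a variable. This is done in
Sect.~\ref{branch}.

Two limitations should be stated. We do not obtain polynomials with integer
coefficients, so the strong form of Chinburg's conjecture remains open. We also
prove nothing about linear independence of the numbers above. In particular we do
not settle the two central conjectures on $H_3(\PSL(2,\C);\Z)$, namely rigidity
and the injectivity of the Cheeger-Simons class (see \cite{neumann2}).

The case $n=1$ of Theorem \ref{main} is due to Dubickas \cite{dubickas}.
Sect.~\ref{prelim} rests on a formula of Cassaigne and Maillot \cite{maillot},
whose relation to hyperbolic polyhedra with horospheres is explained by Bobenko,
Pinkall and Springborn \cite{bps}. The area preserving map in Lemma \ref{odd} is
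taken from Passare \cite{passare}.

\section{A preliminary version for Bianchi manifolds}\label{prelim}

Consider a Euclidean triangle with sides $a,b,c$ and opposite angles
$\alpha,\beta,\gamma$. Let $\Delta$ be the ideal simplex with these dihedral
angles. The formula of Cassaigne and Maillot \cite{maillot} is
\begin{equation}\label{cm}
\pi\,m(a+bx+cy)=\vol(\Delta)+\alpha\log a+\beta\log b+\gamma\log c .
\end{equation}

\begin{theorem}\label{bianchi}
Let $\chi$ be the character of an imaginary quadratic field $F$. There are a
polynomial $P\in\Q[x,y]$ and a positive integer $I$ with
$m(P)=\frac23I\,L'(\chi,-1)$.
\end{theorem}

\begin{proof}
By \cite{lst} there is a torsion free subgroup $\Gamma\subset\PSL(2,\mathcal O_F)$
of finite index $I$ such that $M=\Hy^3/\Gamma$ is triangulated by non-degenerate
geodesic ideal simplices. Represent each parabolic point by a vector in $F^2$,
equivariantly up to sign. For an edge $e$ whose ends are represented by $v,v'$
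put $\lambda_e=|\det(v,v')|$. This depends only on the edge of $M$, and
$\lambda_e^2\in\Q$.

For a simplex $\Delta$ with vertices $v_0,\dots,v_3$ put
\[
a=\lambda_{01}\lambda_{23},\qquad b=\lambda_{02}\lambda_{13},\qquad
c=\lambda_{03}\lambda_{12}.
\]
After applying an element of $\operatorname{SL}(2,\C)$ we have $v_0=(1,0)$ and
$v_j=t_j(z_j,1)$. Then $a=|t_1t_2t_3|\,|z_2-z_3|$, and similarly for $b$ and $c$.
So $a,b,c$ are the sides of a triangle similar to $z_1z_2z_3$. The angle opposite
$a$ is the dihedral angle of $\Delta$ at the edges $01$ and $23$, and likewise for
$b$ and $c$. The dihedral angles around each edge of $M$ add up to $2\pi$, so
summing \eqref{cm} gives
\[
\pi\sum_\Delta m(a+bx+cy)=\vol(M)+2\pi\sum_e\log\lambda_e .
\]
The product $P_\Delta=\prod_{\pm,\pm}(a\pm bx\pm cy)$ involves only
$a^2,b^2,c^2$, so it lies in $\Q[x,y]$. Its measure is $4m(a+bx+cy)$. Hence
$P=\prod_e\lambda_e^{-8}\prod_\Delta P_\Delta$ has rational coefficients and
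$m(P)=4\vol(M)/\pi$. Humbert's formula and the functional equation give
$\vol(M)=I\pi L'(\chi,-1)/6$.
\end{proof}

\section{Logarithmic periods as volumes}

From now on $d=n-1$ and $T=\T^d$. A \emph{Nash} function is one that is real
analytic and semialgebraic. Our reference for real algebraic geometry is
\cite{bcr}, where the theory is developed over any real closed field, and so over
$\kk$.

Give $G_k=\T^{n-k}\times\R_{>0}^k$ the invariant volume form that is the product
of the forms $d\theta$ and $d\log r$ on its factors. A \emph{region} is a
relatively compact semialgebraic subset of $G_k$.

\begin{lemma}\label{odd}
For $\omega\in\LL_n$ the number $\Re(\omega/i^{n-1})$ is a rational linear
combination of volumes of regions in $G_1$.
\end{lemma}

\begin{proof}
Substitute $df_j/f_j=d\log|f_j|+i\,d\arg f_j$ in $I(f)$ and expand. A term with
$k$ factors $d\log|f_j|$ is $\pm i^{n-k}$ times the pull-back of the volume form
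by a continuous semialgebraic map $[0,1]^n\to G_k$. Up to measure zero, the cube
is a finite union of open semialgebraic sets on each of which this map either has
rank less than $n$ or is a diffeomorphism onto a region. So the integral converges
absolutely and is a signed sum of volumes of regions. Only the terms with $k$ odd
contribute to $\Re(I(f)/i^{n-1})$.

It remains to lower $k$ by two when $k\ge3$. On the upper half plane, the maps
\[
z\mapsto(|z|,|1-z|)\qquad\text{and}\qquad
z\mapsto\Bigl(\frac z{|z|},\frac{1-z}{|1-z|}\Bigr)
\]
are Nash diffeomorphisms onto open sets $\Omega\subset\R_{>0}^2$ and
$\Omega'\subset\T^2$. The real part of $d\log z\wedge d\log(1-z)=0$ says that the
resulting map $\Omega\to\Omega'$ preserves area. Finitely many translates of
$\Omega$ by elements of $\Q_{>0}^2$ cover any compact subset of $\R_{>0}^2$. We
can therefore cut a region in $G_k$ into finitely many pieces and carry each to a
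region in $G_{k-2}$ of the same volume.
\end{proof}

\begin{lemma}\label{shear}
For each region $S\subset G_1$ there is a continuous semialgebraic function
$g\colon T\to\R_{>0}$ with $\vol(S)=(2\pi)^d\int_T\log g\,d\mu$.
\end{lemma}

\begin{proof}
The frontier of $S$ has dimension at most $d$. It therefore lies in the zero set
of a non-zero function $p(x,r)=\sum_\alpha p_\alpha(r)x^\alpha$, where the sum is
over a finite subset of $\Z^d$ and the $p_\alpha$ are non-zero complex
polynomials. For $r>0$ put
\[
u=\frac{r-i}{r+i}\in\T,\qquad \gamma(r)=(u^K,u^{K^2},\dots,u^{K^d})\in T .
\]
For any $x\in T$, the term of index $\alpha$ in the rational function
$r\mapsto p(x\gamma(r),r)$ has order
$\operatorname{ord}_ip_\alpha+\sum_j\alpha_jK^j$ at $r=i$. Fix an integer $K$ so
large that these orders are distinct. Then each curve $r\mapsto(x\gamma(r),r)$
meets the frontier of $S$ in finitely many points. By dominated convergence
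\[
\phi(x)=\int_0^\infty 1_S(x\gamma(r),r)\,\frac{dr}r
\]
is continuous, and by Fubini's theorem $\vol(S)=(2\pi)^d\int_T\phi\,d\mu$. The
integral defining $\phi(x)$ is taken over a bounded number of intervals. So
$g=e^\phi$ is the product of the ratios of their endpoints, and it is
semialgebraic.
\end{proof}

\begin{lemma}\label{easy}
$(2\pi i)^{d}\M_n\subset\LL_n$.
\end{lemma}

\begin{proof}
Let $P$ be a non-zero polynomial over $\Q$. A monomial substitution from
$\operatorname{GL}(n,\Z)$ does not change $m(P)$. Using a vertex of the Newton
polytope, we can thus arrange that the leading coefficient of $P$ in $x_n$ is a
monomial $c\,x^\alpha$. Let $y_j(x)$ be the roots of $P$ in $x_n$, for $x\in T$.
The function $g=|c|\prod_j\max(1,|y_j|)$ is continuous and semialgebraic on $T$,
and $m(P)=\int_T\log g\,d\mu$ by Jensen's formula. Let $e\colon[0,1]\to\T$ be a
semialgebraic loop of degree one. Put $f_j=e(t_j)$ for $j\le d$ and
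$f_n=1+t_n\bigl(g(f_1,\dots,f_d)-1\bigr)$. Then $I(f)=(2\pi i)^dm(P)$.
\end{proof}

These three lemmas reduce Theorem \ref{main} to the following statement.

\begin{theorem}\label{continuous}
If $g\colon T\to\R_{>0}$ is continuous and semialgebraic, then
$\int_T\log g\,d\mu\in\M_n$.
\end{theorem}

\section{Isolating a piece of one branch}\label{branch}

\begin{definition}
Let $w_1,\dots,w_l$ ($l\ge0$) be Nash functions on a Nash manifold of dimension
$d$. Assume that at each point the differentials of those $w_j$ that vanish there
are linearly independent. A compact connected component $N$ of the set
$\{w_1\ge0,\dots,w_l\ge0\}$ will be called a \emph{plate}. We write
$w=w_1\cdots w_l$ and $\partial N=N\cap\{w=0\}$. A Nash map on $N$ means a Nash
map on a neighbourhood of $N$.
\end{definition}

\begin{proposition}\label{plate}
Let $N$ be a plate and $x\colon N\to T$ a Nash immersion. Let $y$ be a positive
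Nash function on $N$ that equals $1$ on $\partial N$. Then
\[
\int_N\log y\;|x^*\mu|\in\M_n .
\]
\end{proposition}

The idea is to multiply $y$ by an algebraic function $\nu$ that has absolute value
$1$ on $N$ and is far from the unit circle on the remaining branches. Those
branches then contribute to a Mahler measure in a way that can be cancelled.

\begin{proof}
Choose a connected open semialgebraic neighbourhood $N'$ of $N$ on which $x$ is
an immersion and $y>0$, and in which $N$ is the set where all $w_j\ge0$. Near a
point of $\partial N$, the $w_j$ that vanish there are part of a coordinate
system. The analytic function $\log y$ vanishes on an open part of each of the
corresponding hyperplanes, so it is locally divisible by $w$. After shrinking
$N'$ and multiplying the $w_j$ by positive rationals we may assume that
\begin{equation}\label{bound}
|w_j|\le1,\qquad|\log y|\le C_0|w|\qquad\text{on }N'.
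\end{equation}
For a large integer $s$, both $y(1+w/2)^s$ and $(1+w/2)^s$ are at least $1$ on
$N$ and satisfy the same hypotheses as $y$. Their quotient is $y$, so we may also
assume that $y\ge1$ on $N$.

\medskip\noindent\emph{Step 1: the space of all branches.}
Let $A=\Q[c_j,s_j]/(c_j^2+s_j^2-1:1\le j\le d)$, with field of fractions $F$. The
real points of $A$ form $T$, by $x_j=c_j+is_j$. The map $x$ embeds $A$ in the
integral domain of real Nash functions on $N'$. Inside the fraction field of that
domain, let $L$ be generated over $F$ by $y$, the $w_j$, and the coordinates of a
Nash embedding of $N'$ in a Euclidean space. All our data are defined over $\kk$,
so $L/F$ is finite.

Let $B$ be the integral closure of $A$ in $L$, and $V=\operatorname{Spec}B$. Let
$\Lambda$ be the set of ring homomorphisms $B\to\C$ that are real on $A$. It is a
compact subset of $V(\C)$. It maps to $T$ with finite fibres, and off a set of
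measure zero each fibre has $[L:F]$ points.

The ring of analytic germs at a point $v\in N'$ is integrally closed, so every
element of $B$ is analytic at $v$. Since $x$ is a local diffeomorphism, these
germs define a local holomorphic section of $V(\C)$ over the complexification of
$T$. The analytic space $V(\C)$ is normal, hence locally irreducible, so this
section is an isomorphism onto an open set. Thus evaluation at $v$ defines an open
map $N'\to\Lambda$.

An element of $L$ that is Nash on $N'$ is holomorphic, and therefore regular, at
each point of the image of this map. This applies to the coordinates of $N'$, so
the map is injective. We regard $N'$ as an open subset of $\Lambda$. It consists
of real points.

\medskip\noindent\emph{Step 2: a cut-off function.}
By what was just said, the ideal of those $a\in B$ for which $ay$, $a/y$ and all
$aw_j$ lie in $B$ has no zero on $N'$. Let $a$ be the sum of the squares of a
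finite set of generators of this ideal. Then $a>0$ on $N'$, and there is a
constant $C$ with
\begin{equation}\label{growth}
1,\ |y|,\ |y|^{-1},\ |w_j|\ \le\ C/|a|\qquad\text{on }\Lambda-\{a=0\}.
\end{equation}

Take a continuous function $\beta\colon\Lambda\to[0,3]$ that is $0$ on $N$ and
$3$ off $N'$. It is invariant under complex conjugation. By the Chinese remainder
theorem, for each $t\in T$ some element of $B\otimes\R$ agrees with $\beta$ on the
fibre over $t$. By compactness that element is close to $\beta$ on nearby fibres.
Combine finitely many such elements by a partition of unity on $T$. Then
approximate the functions of the partition by elements of $A\otimes\R$, and real
coefficients by rational ones. This yields $b_0\in B$ with $|b_0-\beta|\le\frac12$
on $\Lambda$.

For a large integer $s$, the element $b=b_0^{\,s}/a^{l+1}$ of $L$ is real on $N'$
and satisfies
\begin{equation}\label{cutoff}
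|b|\le\tfrac12\ \text{ on }N,\qquad
|b|\ge2(C/|a|)^{l+1}\ \text{ on }\Lambda-N' .
\end{equation}
Here and below we ignore the zeros of $a$, which lie over a set of measure zero.

\medskip\noindent\emph{Step 3: the function $\nu$.}
For each of the $2^l$ choices of signs $\epsilon_j=\pm1$ put
\[
\sigma_\epsilon=b+\sum_{j=1}^l\epsilon_j\,3^{-j}\,w_1\cdots w_{j-1}\sqrt{w_j}.
\]
At a point of $\Lambda$ write $2\sigma_\epsilon=\nu+\nu^{-1}$ with $|\nu|\ge1$,
and put $G_\epsilon=\log|\nu|$. Then
\[
|\Im\sigma_\epsilon|\le\sinh G_\epsilon,\qquad|\sigma_\epsilon|\le e^{G_\epsilon}.
\]
We claim that, for a large integer $K$ and all $\epsilon$,
\begin{equation}\label{gap}
G_\epsilon=0\ \text{ on }N,\qquad
KG_\epsilon\ge\bigl|\log|y|\bigr|\ \text{ on }\Lambda-N .
\end{equation}

On $N$ the number $\sigma_\epsilon$ is real and lies in $[-1,1]$, by \eqref{bound}
and \eqref{cutoff}. So $G_\epsilon=0$ there.

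On $\Lambda-N'$, the sum in $\sigma_\epsilon$ has absolute value at most
$(C/|a|)^l$, by \eqref{growth}. Hence
$e^{G_\epsilon}\ge|\sigma_\epsilon|\ge C/|a|\ge\max(|y|,|y|^{-1})$.

At a point of $N'-N$, let $j$ be the first index with $w_j<0$, and put
$\rho=|w_1\cdots w_{j-1}|\,|w_j|^{1/2}$. Then $\rho\ge|w|$. The number $b$ and the
terms of index less than $j$ are real. The term of index $j$ is purely imaginary,
of absolute value $3^{-j}\rho$. A term of index $j'>j$ contains the factor $w_j$,
so its absolute value is at most $3^{-j'}\rho$. Therefore
\[
\sinh G_\epsilon\ge|\Im\sigma_\epsilon|\ge\tfrac12\,3^{-j}\rho
\ge\tfrac12\,3^{-l}|w| ,
\]
which gives $G_\epsilon\ge\frac14\,3^{-l}|w|$. By \eqref{bound}, the claim
\eqref{gap} holds for $K\ge\max(1,4\cdot3^lC_0)$.

\medskip\noindent\emph{Step 4: the polynomials.}
Let $\tau_K$ be the Chebyshev polynomial, so that
$2\tau_K(\sigma_\epsilon)=\nu^K+\nu^{-K}$. Put
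\[
Q_y(Y)=\Nm_{L/F}\prod_\epsilon
\bigl(Y^2-2\tau_K(\sigma_\epsilon)\,y\,Y+y^2\bigr).
\]
The product over $\epsilon$ is even in each $\sqrt{w_j}$. So it lies in $L[Y]$,
and $Q_y\in F[Y]$. Define $Q_1$ by the same formula with $1$ in place of $y$,
keeping the same $\sigma_\epsilon$ and $K$.

The quadratic factor displayed has roots $y\nu^K$ and $y\nu^{-K}$. By Jensen's
formula and \eqref{gap}, its Mahler measure in $Y$ is $2\log y$ at a point of
$N$, and $\log|y|+KG_\epsilon$ at a point of $\Lambda-N$. The corresponding
measure for $Q_1$ is $KG_\epsilon$ at every point. The difference is therefore
$\log|y|+1_N\log y$. Summing over $\epsilon$ and over the fibres of $\Lambda$, and
integrating over $T$, we obtain
\[
m(Q_y)-m(Q_1)=2^l\Bigl(m(\Nm_{L/F}y)+\int_N\log y\;|x^*\mu|\Bigr).
\]
The three functions whose measures appear here lie in $\Q(i)(x_1,\dots,x_d,Y)$.
If $R$ is such a function and $\overline R$ is obtained by conjugating its
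coefficients, then $R\overline R$ has rational coefficients and
$m(R\overline R)=2m(R)$. So all three measures lie in $\M_n$, and the proposition
follows.
\end{proof}

\section{Proof of Theorem \ref{continuous}}

We shall write $\int_T\log g\,d\mu$ as a rational combination of integrals to
which Proposition \ref{plate} applies. Call a continuous semialgebraic function
$h\colon T\to\R_{>0}$ \emph{pinched} if there is a proper real algebraic subset
$Z\subset T$, defined over $\kk$ and possibly empty, such that $h=1$ on $Z$ and
$h$ is Nash on $T-Z$.

We need two theorems of Efroymson about a Nash manifold $U$
\cite[\S\S8.8, 8.9]{bcr}.
\begin{itemize}
\item \emph{Approximation.} Given continuous semialgebraic functions $e$ and
$\varepsilon>0$ on $U$, there is a Nash function $b$ on $U$ with
$|b-e|<\varepsilon$.
\item \emph{Extension.} Let $W$ be the zero set of a Nash function on $U$. A Nash
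function on a semialgebraic neighbourhood of $W$ agrees on $W$ with some Nash
function on $U$.
\end{itemize}

\begin{lemma}\label{factor}
Every continuous semialgebraic $g\colon T\to\R_{>0}$ is a finite product of
pinched functions.
\end{lemma}

\begin{proof}
The function $g$ is Nash off a proper algebraic subset $Z=\{p=0\}$ of $T$. We use
induction on $\dim Z$. If $Z$ is empty, $g$ is itself pinched. Otherwise choose an
algebraic subset $Z'\subset Z$ of smaller dimension such that $W=Z-Z'$ is a Nash
manifold on which $g$ is Nash. Put $U=T-Z'$. Using a Nash tubular neighbourhood of
$W$ and the extension theorem, we find a Nash function $g_0$ on $U$ equal to $g$
on $W$.

Choose a continuous semialgebraic function $\varepsilon$ on $U$ with
$0<\varepsilon<g$ that tends to $0$ at $Z'$. The function
\[
e=\operatorname{sign}(g-g_0)\max\bigl(|g-g_0|-\varepsilon/2,\,0\bigr)
\]
vanishes near $W$, so $e/p$ is continuous and semialgebraic on $U$. Choose a Nash
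function $b$ on $U$ with $|b-e/p|<\varepsilon/(2+2|p|)$, and put $g'=g_0+pb$. Then
$g'=g$ on $W$, and $|g'-g|<\varepsilon$ on $U$.

Setting $g'=g$ on $Z'$ gives a positive continuous semialgebraic function on $T$
that is Nash off $Z'$. The induction hypothesis applies to $g'$. The quotient
$g/g'$ is pinched, since it is $1$ on $Z$ and Nash off $Z$.
\end{proof}

\begin{lemma}\label{compactify}
Let $h$ be pinched, with $Z$ as in the definition. There are a finite disjoint
union $N$ of plates and a Nash map $f\colon N\to T$ such that
\begin{enumerate}
\item $f$ maps $N-\partial N$ diffeomorphically onto $T-Z$;
\item $h\circ f$ is the restriction of a Nash function on $N$, and it equals $1$
on $\partial N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=\{p=0\}$. Embed $U=T-Z$ as a closed Nash submanifold of $T\times\R^2$ by
$x\mapsto(x,h(x),1/p(x))$. Let $X$ be its Zariski closure, a variety over $\kk$ of
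pure dimension $d$. Each point of $U$ singles out a smooth analytic branch of $X$.
So $U$ lifts to an open subset of the smooth real locus of the normalization of
$X$. Let $V$ be a resolution of the normalization that is an isomorphism over its
smooth locus. Then $U$ is open in $V(\R)$. It is also closed, because it maps
properly to $X(\R)$.

By Hironaka's theorem \cite{hironaka}, $V$ has a smooth projective
compactification $\overline V$ over $\kk$ with the following two properties. The
boundary is a simple normal crossing divisor $D_1\cup\dots\cup D_l$. The real
coordinates of $T$ and the function $h$ extend to morphisms
$\overline V\to\mathbb P^1$. These functions are bounded on $U$, so they are Nash
near the closure of $U$ in $\overline V(\R)$.

Each $D_j(\R)$ is the transverse zero set of a section of a Nash line bundle on
$\overline V(\R)$. The fibre product of the unit sphere bundles of these line
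bundles is a Nash covering of $\overline V(\R)$ of degree $2^l$. On this covering
the sections become functions $w_1,\dots,w_l$. The set where all $w_j>0$ maps
diffeomorphically onto $V(\R)$. Let $N$ be the closure of the part of this set
that lies over $U$. It is a finite union of plates, and the projection
$f\colon N\to T$ satisfies (1).

A sequence in $U$ that converges to a point of $\partial N$ leaves every compact
subset of $U$. So $f(\partial N)\subset Z$, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{continuous}]
By Lemma \ref{factor} we may replace $g$ by a pinched function $h$. Take $N$ and
$f$ from Lemma \ref{compactify}, and put $y=h\circ f$. Orient $N$ by means of $f$.
We regard $\mu$ as a volume form on $T$, so that
\[
\int_T\log h\,d\mu=\int_N\log y\;f^*\mu .
\]

The map $f$ need not be an immersion along $\partial N$, so we twist it. The flow
of an inward pointing vector field pushes $N$ into its interior. Following it by
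$f$ gives a smooth orientation preserving immersion $N\to T$. Approximate the
coordinates of this immersion in the $C^1$ topology by polynomials with
coefficients in $\Q(i)$, and divide each by its absolute value. This gives an
orientation preserving Nash immersion $z\colon N\to T$.

For an integer $K$ let $x_K=f\cdot z^K$, using the group structure of $T$. In each
coordinate we have $d\arg x_K=d\arg f+K\,d\arg z$. Hence $x_K^*\mu$ is a
polynomial in $K$ with leading term $K^dz^*\mu$, and
\[
J(K)=\int_N\log y\;x_K^*\mu
\]
is a polynomial in $K$ of degree at most $d$. For large $K$ the map $x_K$ is an
orientation preserving immersion, so $J(K)\in\M_n$ by Proposition \ref{plate}. By
Lagrange interpolation, $J(0)$ is a rational linear combination of $d+1$ such
values. Thus $\int_T\log h\,d\mu=J(0)\in\M_n$.
\end{proof}

This also completes the proof of Theorem \ref{main}.

\section{Consequences of the main theorem}

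Taking products of cubes shows that $\LL_a\LL_b\subset\LL_{a+b}$. The space
$\LL_1$ contains every logarithm of a non-zero algebraic number, and in particular
$2\pi i$. The simplex $0\le t_1\le\dots\le t_n\le1$ is the image of the cube under
a polynomial map that is a diffeomorphism on the interior. So $\LL_n$ contains the
iterated integral
\begin{equation}\label{iterated}
\int_0^1\frac{df_1}{f_1}\circ\dots\circ\frac{df_n}{f_n}
\end{equation}
for any continuous semialgebraic functions $f_j\colon[0,1]\to\C^*$.

\begin{lemma}\label{polylog}
If $z\ne0,1$ is algebraic, every branch of $\Li_n(z)$ lies in $\LL_n$. Also
$\Li_n(1)\in\LL_n$ for $n\ge2$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear, and we use induction. Continue $\Li_n$ along a
semialgebraic path in $\C-\{0,1\}$ from $\frac12$ to $z$, starting from the
principal branch. Then
\[
\Li_n(z)=\sum_{j=0}^{n-1}\frac{(\log2z)^j}{j!}\Li_{n-j}(\tfrac12)
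+\int_{1/2}^z\frac{dt}{1-t}\circ\frac{dt}t\circ\dots\circ\frac{dt}t .
\]
So all the values in question are congruent to $c=\Li_n(\frac12)$ modulo $\LL_n$.
The identity
\[
\Li_n(z^2)=2^{n-1}\bigl(\Li_n(z)+\Li_n(-z)\bigr)
\]
at $z=\frac12$ gives $c\equiv2^nc$, so $c\in\LL_n$. The same identity at $z=1$
gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volumes}]
(1) By \cite{neumann}, the number $i(\vol(M)+i\cs(M))$ is congruent modulo
$\pi^2\Z$ to a signed sum of values
\[
R(z;p,q)=\Li_2(z)+\tfrac12\log z\log(1-z)
+\tfrac{\pi i}2\bigl(p\log(1-z)+q\log z\bigr)-\tfrac{\pi^2}6 ,
\]
with $p,q\in\Z$. The holonomy of $M$ is defined over $\overline\Q$, so the cross
ratios $z$ can be taken algebraic. By Lemma \ref{polylog},
$\omega=i\vol(M)-\cs(M)$ lies in $\LL_2$ for any real representative of $\cs(M)$.
Now apply Theorem \ref{main} to $\omega\in\LL_2$ and to $\omega\log2\in\LL_3$.

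(2) We may assume that $M$ is oriented. By local rigidity \cite{weil}, its
holonomy can be conjugated to have entries in $\kk$. Straightening a triangulation
writes $\vol(M)$ as a signed sum of volumes of compact simplices whose vertices
have algebraic coordinates in the Klein model.

Let $\Delta$ be such a simplex, non-degenerate, and consider the family $t\Delta$
for $0\le t\le1$. For an edge of length $\ell(t)$, the function $e^{\ell(t)}$ is
continuous and semialgebraic, and $\ell(0)=0$. For a dihedral angle $\theta(t)$ of
any face, $e^{i\theta(t)}$ is continuous and semialgebraic too, its value at $0$
being given by the Euclidean angle. For a face $\Phi$ of dimension $k\ge3$,
Schl\"afli's formula \cite{milnor} reads
\[
d\vol(\Phi)=-\frac1{k-1}\sum_{\Phi'}\vol(\Phi')\,d\theta_{\Phi,\Phi'},
\]
where $\Phi'$ runs over the faces of codimension two in $\Phi$. All these volumes
vanish at $t=0$. Applying the formula repeatedly shows that $\vol(\Delta)$ is a
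rational combination of iterated integrals
$\int_0^1d\ell\circ d\theta_2\circ\dots\circ d\theta_n$. By \eqref{iterated},
$i^{n-1}\vol(\Delta)\in\LL_n$, and Theorem \ref{main} applies.
\end{proof}

The next proposition is the converse to Deninger's theorem mentioned in the
introduction. Up to the factor $i^{n-1}$, the regulator of a symbol
$\{f_1,\dots,f_n\}$ of units is represented by a rational combination of the forms
that appear in it, with the $f_j$ permuted \cite{deninger}.

\begin{proposition}\label{regulator}
Let $f_1,\dots,f_n\colon[0,1]^{n-1}\to\C^*$ be continuous and semialgebraic, and
let $k\le n$ be odd. Then
\[
\frac1{(2\pi)^{n-1}}\int\log|f_1|\,\bigwedge_{j=2}^kd\log|f_j|\wedge
\bigwedge_{j=k+1}^nd\arg f_j\ \in\ \M_n .
\]
\end{proposition}

\begin{proof}
Introduce a further variable $t\in[0,1]$. Put $g_1=1+t(|f_1|-1)$, $g_j=|f_j|$ for
$2\le j\le k$, and $g_j=f_j/|f_j|$ for $j>k$. Then $I(g)$ is $\pm i^{n-k}$ times
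the integral in question. Since $k$ is odd, $i^{n-k}=\pm i^{n-1}$, and Theorem
\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lvalues}]
(1) Let $N$ be the conductor of $\chi$. The hypothesis means that
$\chi(-1)=(-1)^{n-1}$. The evaluation of the quadratic Gauss sum and the
functional equation give
\begin{gather*}
\sum_{a\bmod N}\chi(a)\Li_n(e^{2\pi ia/N})=\pm i^{n-1}\sqrt N\,L(\chi,n),\\
L'(\chi,1-n)=\pm\frac{(n-1)!\,N^{n-1}}2\cdot\frac{\sqrt N\,L(\chi,n)}{(2\pi)^{n-1}} .
\end{gather*}
The sum in the first line lies in $\LL_n$ by Lemma \ref{polylog}, so the result
follows from Theorem \ref{main}.

(2) Let $F$ have degree $r$ and discriminant $d_F$. By \cite{borel} there is an
arithmetic hyperbolic 3-manifold whose volume is a non-zero rational multiple of
$|d_F|^{3/2}\zeta_F(2)/\pi^{2r-2}$. By the functional equation, this is a non-zero
rational multiple of $\pi\zeta_F'(-1)$. Apply Theorem \ref{volumes}.

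(3) The curve $E$ is modular \cite{bcdt}. Beilinson's theorem \cite{beilinson,ss}
therefore provides functions $f_j,g_j\in\Q(E)^*$, a loop $\gamma$ in $E(\C)$
avoiding their zeros and poles, and a number $r\in\Q^*$, such that
\[
\frac1{2\pi}\sum_j\int_\gamma\bigl(\log|f_j|\,d\arg g_j-\log|g_j|\,d\arg f_j\bigr)
=r\,L'(E,0).
\]
The integrands are closed forms, so $\gamma$ can be taken semialgebraic. The left
side then lies in $\M_2$ by Proposition \ref{regulator}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{beilinson} A. A. Beilinson, \emph{Higher regulators and values of
$L$-functions}, J. Soviet Math. 30 (1985), 2036--2070.
\bibitem{bm} M.-J. Bertin and M. Mehrabdollahei, \emph{An exact family of
bivariate polynomials and variants of Chinburg's conjectures}, preprint, 2024.
\bibitem{bps} A. Bobenko, U. Pinkall and B. Springborn, \emph{Discrete conformal
maps and ideal hyperbolic polyhedra}, Geom. Topol. 19 (2015), 2155--2215.
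\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry},
Springer, 1998.
\bibitem{borel} A. Borel, \emph{Commensurability classes and volumes of
hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981), 1--33.
\bibitem{boyd1} D. W. Boyd, \emph{Mahler's measure and special values of
$L$-functions}, Experiment. Math. 7 (1998), 37--82.
\bibitem{boyd2} D. W. Boyd, \emph{Mahler's measure and invariants of hyperbolic
manifolds}, in Number theory for the millennium I, A K Peters, 2002, 127--143.
\bibitem{brv} D. W. Boyd and F. Rodriguez-Villegas, \emph{Mahler's measure and
the dilogarithm} I, Canad. J. Math. 54 (2002), 468--492; II, with an appendix by
N. M. Dunfield, preprint, 2003.
\bibitem{bcdt} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the
modularity of elliptic curves over $\Q$}, J. Amer. Math. Soc. 14 (2001), 843--939.
\bibitem{deninger} C. Deninger, \emph{Deligne periods of mixed motives,
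$K$-theory and the entropy of certain $\Z^n$-actions}, J. Amer. Math. Soc. 10
(1997), 259--281.
\bibitem{dubickas} A. Dubickas, \emph{Mahler measures generate the largest
possible groups}, Math. Res. Lett. 11 (2004), 279--283.
\bibitem{hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic
variety over a field of characteristic zero}, Ann. of Math. 79 (1964), 109--326.
\bibitem{hmr} D. Hokken, M. Mehrabdollahei and B. Ringeling, \emph{Relating
Mahler measures and Dirichlet $L$-values: new evidence for Chinburg's
conjectures}, preprint, 2026.
\bibitem{lst} F. Luo, S. Schleimer and S. Tillmann, \emph{Geodesic ideal
triangulations exist virtually}, Proc. Amer. Math. Soc. 136 (2008), 2625--2630.
\bibitem{maillot} V. Maillot, \emph{G\'eom\'etrie d'Arakelov des vari\'et\'es
toriques et fibr\'es en droites int\'egrables}, M\'em. Soc. Math. France 80 (2000).
\bibitem{milnor} J. Milnor, \emph{The Schl\"afli differential equality}, in
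Collected papers, vol. 1, Publish or Perish, 1994.
\bibitem{neumann} W. D. Neumann, \emph{Extended Bloch group and the
Cheeger-Chern-Simons class}, Geom. Topol. 8 (2004), 413--474; working version
\emph{Extended Bloch group and the Chern-Simons class}, arXiv, 2002.
\bibitem{neumann2} W. D. Neumann, \emph{Realizing arithmetic invariants of
hyperbolic 3-manifolds}, arXiv:1108.0062.
\bibitem{passare} M. Passare, \emph{How to compute $\sum1/n^2$ by solving
triangles}, Amer. Math. Monthly 115 (2008), 745--752.
\bibitem{ray} G. A. Ray, \emph{Relations between Mahler's measure and values of
$L$-series}, Canad. J. Math. 39 (1987), 694--732.
\bibitem{ss} N. Schappacher and A. J. Scholl, \emph{Beilinson's theorem on
modular curves}, in Beilinson's conjectures on special values of $L$-functions,
Academic Press, 1988, 273--304.
\bibitem{smyth} C. J. Smyth, \emph{On measures of polynomials in several
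variables}, Bull. Austral. Math. Soc. 23 (1981), 49--63.
\bibitem{weil} A. Weil, \emph{On discrete subgroups of Lie groups} II, Ann. of
Math. 75 (1962), 578--602.
\end{thebibliography}
\end{document}
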